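\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{The Rupture Set of an Electrostatic--Elastic Membrane System\\ in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the rupture set $\{u=0\}$ of H\"older continuous stationary solutions of $\Delta u=\frac{f(x)}{u^2}+P$ in $\R^N$ ($N\ge3$), where $f>0$ is smooth and $P\ge0$. This set is known to be $(N-2)$-rectifiable. We prove that, apart from a set of dimension at most $N-3$, it is locally a closed subset of a $C^\infty$ submanifold of codimension two. At every point of this top stratum the tangent function is unique, and $u$ has an asymptotic expansion to all orders. Conversely, every closed subset of $\R^{N-2}$ is the rupture set of a stationary solution for some smooth $f>0$. No stability or nondegeneracy is assumed. The singular profile has infinite Morse index, and its oscillating Jacobi fields are excluded by a sign property of the cubic term in the energy.
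\end{abstract}

\section{Introduction}

This paper concerns nonnegative solutions of
\begin{equation}\label{eq}
\Delta u=\frac{f(x)}{u^2}+P\quad\text{in }\Omega\subset\R^N,
\end{equation}
where $0<f\in C^\infty(\Omega)$ and $P\ge0$ is a constant. In the membrane model of \cite{BP,EGG}, $u$ is the gap between the membrane and the ground plate, $f$ is the permittivity profile with the voltage absorbed into it, and $P$ is the pressure. The singularities of $u$ form the \emph{rupture set} $Z=\{u=0\}$.

Following \cite{GW1,DWW,WZ}, we call $u\ge0$ a \emph{stationary solution} if $u\in C^{2/3}_{loc}\cap H^1_{loc}$, $u^{-2}\in L^1_{loc}$, equation \eqref{eq} holds in distributions, and
\begin{equation}\label{stat}
\int\Big(\frac12|\nabla u|^2-\frac fu+Pu\Big)\dv X-DX(\nabla u,\nabla u)-\frac{X\cdot\nabla f}{u}=0
\end{equation}
for all $X\in C_c^1(\Omega;\R^N)$. For constant $f$ and $P=0$, this class contains all limits of bounded sequences of classical solutions \cite{DWW}. A \emph{tangent function} at $x_0\in Z$ is a locally uniform limit of $s^{-2/3}u(x_0+s\,\cdot)$ along some sequence $s\to0$.

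In the plane, Guo, Zhang and Zhou \cite{GZZ} classified the homogeneous profiles for $f=\lambda|x|^\alpha$. Under a nondegeneracy hypothesis they proved that the tangent function is unique, and they found the next term of the expansion at isotropic ruptures; see also \cite{LZ}. For $N\ge3$ ruptures need not be isolated, and much less is known. After the dimension bounds of \cite{JL,GW1,DP}, D\'avila, Wang and Wei \cite{DWW} obtained the sharp estimate $\dim Z\le N-2$ for stationary solutions. Wang and Zhang \cite{WZ} proved that $Z$ is $(N-2)$-rectifiable with locally finite Minkowski content. Both papers treat constant $f$, and both leave open whether the tangent function is unique and whether $Z$ has any smoothness.

Our first purpose is to answer these two questions on the top stratum of $Z$. Write $d_M$ for the distance to a set $M$, and put
\[
c(x)=\big(\tfrac94f(x)\big)^{1/3}.
\]
We call $x_0\in Z$ \emph{cylindrical} if at least one tangent function at $x_0$ equals $c(x_0)d_T^{2/3}$ for an $(N-2)$-plane $T$. The set of cylindrical points is denoted by $Z_c$.

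\begin{thm}\label{thm1}
Let $N\ge3$ and let $u$ be a stationary solution of \eqref{eq}.
\begin{enumerate}
\item The set $Z\setminus Z_c$ has Hausdorff dimension at most $N-3$, and it is countable if $N=3$.
\item For each $x_0\in Z_c$ there are a ball $B$ centered at $x_0$ and an $(N-2)$-dimensional $C^\infty$ submanifold $M$ such that $S:=Z_c\cap\bar B$ is a compact subset of $M$. Moreover, for every $K>0$,
\begin{equation}\label{main}
\big|u-c\,d_M^{2/3}\big|\le C_K\big(d_M^{5/3}+d_S^{K}\big)\quad\text{in }B.
\end{equation}
\end{enumerate}
\end{thm}

The full expansion behind \eqref{main} is given in Proposition \ref{allorders}. Rescaling \eqref{main} gives at once the following.

\begin{cor}\label{cor}
At every $x_0\in Z_c$ the tangent function is unique. With $T=T_{x_0}M$,
\[
\sup_{|x|\le1}\big|s^{-2/3}u(x_0+sx)-c(x_0)d_T(x)^{2/3}\big|\le Cs^{2/3}\quad\text{as }s\to0^+.
\]
\end{cor}

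Estimate \eqref{main} allows $S$ to have gaps in $M$, provided that $u|_M$ vanishes to infinite order on $S$. Our second purpose is to show that nothing more can be said about $S$.

\begin{thm}\label{thm2}
Let $N\ge3$ and let $S\subset\R^{N-2}$ be closed and nonempty. There are a neighborhood $\Omega$ of $\{0\}\times S$ in $\R^2\times\R^{N-2}$, a function $0<f\in C^\infty(\Omega)$, and a stationary solution of \eqref{eq} with $P=0$, such that $Z=Z_c=\{0\}\times S$.
\end{thm}

Thus, up to a local diffeomorphism, the sets that occur as $Z_c$ are exactly the closed subsets of $\R^{N-2}$. The function $f$ in Theorem \ref{thm2} is constant to infinite order at $\{0\}\times S$. We do not decide whether gaps can occur when $f$ is analytic, and we do not treat uniqueness at points of $Z\setminus Z_c$.

Let us explain the main difficulty. If $r$ is the distance to $T$, the operator obtained by linearizing at the cylinder is $\Delta+\frac{8}{9r^2}$. It has infinite Morse index in every neighborhood of $T$, and its Jacobi fields $r^{\pm i\sqrt8/3}$ oscillate. They come from smooth positive solutions that converge to the cylinder, so closeness to the cylinder does not force any rupture. The work on cylindrical tangent cones of minimal surfaces in \cite{S1,S2,Sz} uses either an absence of gaps or a minimizing cross-section, and neither is available here.

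Instead we compare $u$ with an approximate solution $v$ and keep the cubic term $(u-v)^3/(uv)^2$ of the energy expansion. This term has no pointwise sign. We show that, after normalization, it converges to a \emph{nonnegative} measure on $T$, which controls both the oscillating Jacobi fields and the concentration of energy. This measure enters the monotonicity formula of every homogeneity greater than $2/3$ with a favorable sign, and so it must vanish.

Several ideas are taken from earlier work. The blow-up with a non-concentration estimate, and the first inequality of Lemma \ref{loj}, follow Simon \cite{S1}. Identity \eqref{monneau} is in the spirit of Monneau's formula \cite{M}. Expanding to high order and applying Whitney's theorem is the strategy of \cite{FS,FZ} for the obstacle problem; see \cite{HR} for higher regularity of $C^{1,\alpha}$ singular strata of minimal submanifolds. Theorem \ref{thm2} is modeled on Simon's construction \cite{S3}; see also \cite{JLY}.

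Section 2 collects the basic properties of stationary solutions and proves Theorem \ref{thm1}(1). In Section 3 we linearize along a rupture and establish the sign property. Section 4 completes the proof of Theorem \ref{thm1}, and Section 5 proves Theorem \ref{thm2}. Two lemmas are deferred to Appendices A and B.

\section{Stationary Solutions and Tangent Functions}

Throughout the paper we write
\[
A=\tfrac23,\quad \omega^2=2A^2=\tfrac89,\quad m=N-2,\quad x=(z,y)\in\R^2\times\R^m,\quad V=r^A,
\]
where $(r,\theta)$ are polar coordinates for $z$. The \emph{axis} is $\{r=0\}$. We abbreviate $g_y=\nabla_yg$ and $Xg=X\cdot\nabla g$.

After translating $x_0\in Z$ to the origin and dividing $u$ by $c(x_0)$, we have $u(0)=0$ and $f(0)=A^2$. We then call $u$ \emph{normalized}, and say that its \emph{data have size $\eta$} if $\|f-A^2\|_{C^3(B_2)}+P\le\eta$. The rescaling $s^{-A}u(s\,\cdot)$ has the same H\"older seminorm as $u$, and its data have size $O(s)$. Constants may depend on $N$, on bounds for the data and the H\"older norm, and on the radii and test functions involved.

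\begin{lem}\label{compact}
Let $u_j$ be stationary solutions in $B_2$ that are bounded in $C^{2/3}$, with $f_j\to f>0$ in $C^1$ and $P_j\to P$. Then, locally uniformly in $x$,
\begin{equation}\label{morrey}
\int_{B_s(x)}u_j^{-2}\le Cs^{N-2A},\qquad \int_{B_s(x)}\big(|\nabla u_j|^2+u_j^{-1}\big)\le Cs^{N-A}.
\end{equation}
A subsequence converges to a stationary solution, locally uniformly and in $H^1_{loc}$, and $u_j^{-1}$, $u_j^{-2}$ converge in $L^1_{loc}$.
\end{lem}

For constant data this is in \cite{DWW}; a proof is given in Appendix A. For normalized $u$ define
\[
W(s)=s^{-N+A}\int_{B_s}\Big(\frac12|\nabla u|^2-\frac fu\Big)-\frac A2s^{-N+A-1}\int_{\partial B_s}u^2 .
\]
Take $X=\zeta(|x|)x$ in \eqref{stat} and test \eqref{eq} with $\zeta(|x|)u$. As in \cite{GW1,DWW}, for data of size $\eta$ and a.e. $s\le1$ we get
\begin{equation}\label{mono}
W'(s)=s^{-N-2A}\int_{\partial B_s}(x\cdot\nabla u-Au)^2+O(\eta).
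\end{equation}
The error term is $-s^{-N+A-1}\int_{B_s}[x\cdot\nabla f/u+P(x\cdot\nabla u-Au)]$, which is bounded by \eqref{morrey}. The \emph{density} is $\Theta(x_0)=W(0^+)$, and $\Theta_0$ denotes the density of $V$.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm1}(1).}
By Lemma \ref{compact} and \eqref{mono}, tangent functions exist and are stationary solutions with constant $f$ and $P=0$, homogeneous of degree $A$. The density is upper semicontinuous along converging sequences of solutions and points. A homogeneous solution has its largest density at the origin, and it attains this value exactly on its subspace of translation invariance \cite[Section 5]{DWW}.

These are the hypotheses of the Almgren--Federer stratification theorem \cite{Wh}; compare \cite[Part 1]{WZ}. Hence the points at which no tangent function is invariant along an $(N-2)$-plane form a set of dimension at most $N-3$, which is countable if $N=3$.

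A normalized tangent function that is invariant along the axis has the form $r^Aw(\theta)$. Here $w>0$, since otherwise $w^{-2}\notin L^1(S^1)$ by H\"older continuity. By \cite[Theorem 1.2]{GZZ} with $\alpha=0$, the only positive solution of $w''+A^2w=A^2w^{-2}$ on $S^1$ is $w\equiv1$. This proves the assertion. \qed
\medskip

We also need a planar Liouville theorem, proved in Appendix B.

\begin{lem}\label{liouville}
Let $U$ be a stationary solution in $\R^2$ with $f=A^2$, $P=0$ and finite $C^{2/3}$ seminorm. If $U-V=O(r^{-3/8})$ as $r\to\infty$, then $U=V$.
\end{lem}

\section{Linearization along a Rupture}

\subsection{Jacobi fields and models}

Let $L=\Delta+\omega^2r^{-2}$, and set $\gamma_1=-\frac13$ and $\gamma_k=\sqrt{k^2-\omega^2}$ for $k\ge2$. Note that $\gamma_2>A+1$. A \emph{regular Jacobi field} is a finite real linear combination of solutions of $L\psi=0$ of the form
\[
r^{\gamma_k}q(r^2,y)e^{\pm ik\theta},\qquad k\ge1,\quad q\text{ a polynomial}.
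\]
Let $\cP_d$ be the finite-dimensional space of those that are homogeneous of degree $d$. The degrees with $\cP_d\ne0$ form a discrete set.

Let $\cA$ be the algebra of real finite sums of monomials $y^\beta r^\gamma(\log r)^le^{ik\theta}$ with $\gamma>1$ or $(\gamma,l)=(1,0)$. Such a monomial has \emph{degree} $|\beta|+\gamma$. We record three facts.

\begin{itemize}
\item[(J1)] Each $\psi\in\cP_d$ equals $-\hat b(y)\cdot\nabla_zV+V\hat w$, where $\hat b$ is a homogeneous polynomial of degree $d-A+1$ and $\hat w\in\cA$ has degree $d-A$. Also $\psi=XV$ for a $C^1$ vector field $X$ that is smooth off the axis. The space $\cP_A$ consists of the infinitesimal rotations of $V$, and $\cP_d=0$ for $A<d<A+1$.
\item[(J2)] The spaces $\cP_d$ are mutually orthogonal in $L^2(S^{N-1})$. They span a dense subspace of the functions with zero mean in $\theta$.
\item[(J3)] For concentric balls $B'\Subset B$ about the origin, every regular Jacobi field satisfies $\|\psi_y\|_{L^2(B')}+\|r\nabla\psi\|_{L^2(B')}\le C\|\psi\|_{L^2(B)}$.
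\end{itemize}

Fact (J1) is read off from the exponents. For the others, note that $L\psi=0$ is equivalent to $\dv(r^{2\gamma_k}\nabla q)=0$, and that $\Delta+2\gamma_kr^{-1}\partial_r$ preserves polynomials in $(r^2,y)$. The usual proof for spherical harmonics then gives (J2). Caccioppoli's inequality for $q$, whose constant does not depend on $k$, gives the bound on $\psi_y$ in (J3). Scaled interior estimates give the bound on $r\nabla\psi$.

Now let $u$ be normalized, and let $b:\R^m\to\R^2$ be a polynomial with $b=O(|y|^2)$. Parametrize the graph $M_b$ of $b$ near $0$ by a volume-preserving map $\Gamma(y)$, obtained by replacing $y_1$ by the integral of the area element in $y_1$. Let $n_1,n_2$ be the orthonormal normal frame obtained from $e_1,e_2$ by projection and Gram--Schmidt. Define the chart
\[
\Phi(z,y)=\Gamma(y)+A\,f(\Gamma(y))^{-1/2}(z_1n_1+z_2n_2).
\]
We keep the name $u$ for $u\circ\Phi$. It is stationary for $\int\frac12a(\nabla u,\nabla u)-F/u+\tilde Pu$, where $a,F,\tilde P$ are smooth, $a(0)=I$, and
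\begin{equation}\label{chart}
a^{zz}=I,\qquad a^{zy}=0,\qquad F=A^2\qquad\text{on the axis}.
\end{equation}
A \emph{model} is a pair $(b,w)$ with $w\in\cA$. We identify it with the function $v=V(1+w)$ in this chart. Its residual is
\[
\cR=\dv(a\nabla v)-Fv^{-2}-\tilde P,
\]
and it has \emph{accuracy $K$} if $|\cR|\le Cr^{A-1}|x|^K$ near $0$.

\begin{lem}\label{formal}
For each $K$, the function $r^{2-A}\cR$ is an element of $\cA$ up to $O(r|x|^K)$. If this expansion has no terms of degree less than $D$, then accuracy $K$ can be reached by adding to $w$ terms of degree at least $D$. These terms stay bounded in a fixed finite-dimensional space when $(b,w)$ does and the derivatives of $f$ are bounded.
\end{lem}

\begin{proof}
Insert the Taylor polynomials of $a,F,\tilde P$ and $(1+w)^{-2}$. The term $\Delta_zV-A^2V^{-2}$ vanishes. By \eqref{chart}, every other term gains a factor of order $r$. This gives the expansion.

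Let $q$ be a term of degree $D'\in[D,D+1)$. Since $A+1\neq\pm\gamma_k$, the equation $(\Delta_z+\omega^2r^{-2})(Vw')=-r^{A-2}q$ can be solved in $\cA$ monomial by monomial, with at most one more logarithm. The error $\Delta_y(Vw')$ has the same degree and a lower degree in $y$. Finitely many repetitions therefore give $L(Vw')=-r^{A-2}q$ with $w'$ of degree $D'$.

Adding $w'$ to $w$ removes $q$ and creates only terms of degree at least $D'+1$. We do this for all such $q$, replace $D$ by $D+1$, and continue. All coefficients are polynomial in those of $w$ and in finitely many Taylor coefficients of $a,F,\tilde P$.
\end{proof}

\subsection{Estimates near the axis}

In this subsection we work in a ball $B$ about the origin, where \eqref{chart} holds and
\begin{equation}\label{flat}
\begin{gathered}
\|\Phi-\mathrm{id}\|_{C^2}+\|a-I\|_{C^2}+\|F-A^2\|_{C^2}+\|\tilde P\|_{C^1}\le\eta,\\
|w|+r|\nabla_zw|+|w_y|\le\eta r,\qquad |\cR|\le\rho\,r^{A-1}.
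\end{gathered}
\end{equation}
After rescaling by $s$, a model of accuracy $K$ satisfies \eqref{flat} with $\eta=O(s)$ and $\rho=O(s^{K+1})$. We set $\phi=u-v$ and
\[
G=\frac{A^2\phi^2}{uv^2},\quad \cE=|\nabla\phi|^2-2G,\quad \cC=\frac{A^2\phi^3}{u^2v^2},\quad
\cQ=|\nabla\phi|^2+\frac{\phi^2}{v^3}+\frac{\phi^2}{u^2v}.
\]
The functions $G$ and $\cC$ are integrable, and $G+|\cC|\le C\cQ$. Let $\delta\le C$ be any number such that
\[
\delta^2\ge\rho^2+\int_B(\phi^2+|\phi_y|^2).
\]

\begin{lem}\label{nonconc}
If $\eta$ is small and $B'\Subset B$, then for $0<s\le C$,
\begin{equation}\label{nc}
\int_{B'}r^2\cQ\le C\int_B\phi^2+C\rho^2,\qquad \int_{B'\cap\{r<s\}}r\,\cQ\le Cs^{1/4}\delta^2 .
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1.} Let $D$ be a ball whose radius is a small fixed multiple of its distance $t$ from the axis. We claim that
\begin{equation}\label{whit}
\int_D\cQ\le Ct^{-2}\int_{2D}\phi^2+Ct^2\int_{2D}\cR^2 .
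\end{equation}
By scaling we may take $t=1$. If $\|\phi\|_{L^2(2D)}$ is small, then $|\phi|\le v/2$ in $\frac32D$ by H\"older continuity, and \eqref{whit} is Caccioppoli's inequality. Otherwise \eqref{morrey} gives $\int_D\cQ\le C(1+\sup_D\phi^2)\le C\int_{2D}\phi^2$.

Summing \eqref{whit} proves the first estimate in \eqref{nc}. The second one follows in the same way once we show, in a ball between $B'$ and $B$, that
\begin{equation}\label{shell}
\int_{\{s/2<r<s\}}\phi^2\le Cs^{5/4}\delta^2 .
\end{equation}

\textbf{Step 2.} Let $\sigma=\frac{25}{24}$. For a point $(0,y)$ of that ball and $s\le s_0$, put
\[
e(s)^2=s^{-N-2A}\!\!\int_{\{s/2<r<s\}\times B_s(y)}\!\!\phi^2,\qquad
\tau(s)^2=s^{-N+A}\!\!\int_{\{r<s\}\times B_s(y)}\!\!|\phi_y|^2 .
\]
Since $e(s)\le Cs^{-A}$, the function $s^\sigma e(s)$ is bounded. We claim that
\begin{equation}\label{column}
\sup_s s^\sigma e(s)\le C\big(\delta+\sup_s s^\sigma\tau(s)\big).
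\end{equation}
Suppose this fails along a sequence with $\eta_j\to0$ and $C=j$. Choose $s_j$ at which $s^\sigma e_j(s)$ is at least half its supremum. Then $s_j\to0$. Rescale by $s_j$ about $(0,y_j)$. In the new variables, for each $R>0$,
\[
e_j(R)\le2R^{-\sigma}e_j(1),\qquad \tau_j(R)=o(e_j(1)),\qquad \rho_j=o(e_j(1)).
\]
Note that $A-\sigma=-\frac38$. After passing to a subsequence there are three cases.

If $e_j(1)\to\infty$, then $u_j/e_j(1)$ tends to a nonzero constant by the H\"older bound. So $e_j(R)/e_j(1)\to R^{-A}$, which is impossible for large $R$.

If $e_j(1)\to0$, then $\phi_j/e_j(1)$ converges off the axis to a nonzero solution of $L\phi=0$. It is independent of $y$, and $|\phi|\le Cr^{-3/8}$ for all $r>0$. Its Fourier modes are combinations of $r^{\pm i\omega}$ or of $r^{\pm\gamma_k}$, so they all vanish. This is a contradiction.

If $e_j(1)$ has a positive finite limit, Lemma \ref{compact} gives a stationary solution $U\ne V$ that is independent of $y$. The bounds on $e_j(R)$ and interior estimates give $U-V=O(r^{-3/8})$ at infinity. This contradicts Lemma \ref{liouville}, and \eqref{column} is proved.

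\textbf{Step 3.} We have $\int\tau(s)^2dy\le Cs^{-2A}\delta^2$ and $\sigma>A$. Bounding the supremum by a dyadic sum, we get from \eqref{column} that $\int e(s)^2dy\le Cs^{-2\sigma}\delta^2$. Since $2+2A-2\sigma=\frac54$, this is \eqref{shell}.
\end{proof}

We call $\lambda$ \emph{axisymmetric} if it is a smooth function of $(r^2,y)$.

\begin{lem}\label{ident}
Let $\lambda\in C_c^\infty(B)$ be axisymmetric. Up to errors bounded by $C(\eta\delta^2+\rho\delta)$,
\begin{align}
\int\lambda(\cE+\cC)&=\frac12\int\phi^2\Delta\lambda,\label{O}\\
A\int\lambda\,\cC&=\int\lambda|\phi_y|^2-\int(\nabla\lambda\cdot\nabla\phi)\,r\phi_r+\frac12\int r\lambda_r\,\cE,\label{T}\\
A\int\lambda\,\cC&=\frac12\int(m\lambda+x\cdot\nabla\lambda)\,\cE-\int(\nabla\lambda\cdot\nabla\phi)(x\cdot\nabla\phi).\label{D}
\end{align}
\end{lem}

\begin{proof}
We have
\begin{equation}\label{diff}
\dv(a\nabla\phi)=F(u^{-2}-v^{-2})-\cR
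\end{equation}
weakly in $B$, and $A^2\phi(v^{-2}-u^{-2})=2G-\cC$. Testing \eqref{diff} with $\lambda\phi$ gives \eqref{O}, up to errors that we estimate below.

For a vector field $X$ put
\[
\mathcal B_X(g,h)=\int\dv(a^{ij}X)\,g_ih_j-a^{ij}\partial_jX^k(g_ih_k+h_ig_k).
\]
Stationarity says that $\frac12\mathcal B_X(u,u)-\int u^{-1}\dv(FX)+\int u\dv(\tilde PX)=0$. The same expression for $v$ equals $\int\cR\,Xv$, because the boundary terms on $\{r=s\}$ are $O(s^{1/3})$. Since $u^{-1}=v^{-1}-\phi v^{-2}+A^{-2}G$, subtraction gives
\begin{equation}\label{expand}
\Lambda_X(\phi)+\frac12\mathcal B_X(\phi,\phi)-A^{-2}\int G\dv(FX)=-\int\cR\,Xv,
\end{equation}
where
\[
\Lambda_X(\phi)=\mathcal B_X(v,\phi)+\int\phi\,\big[v^{-2}\dv(FX)+\dv(\tilde PX)\big].
\]
Suppose first that $X$ is smooth and supported off the axis. Then
\[
\mathcal B_X(v,\phi)=\int Xv\,\dv(a\nabla\phi)+X\phi\,\dv(a\nabla v).
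\]
We use \eqref{diff}, integrate by parts, and note that $A^2v(u^{-2}-v^{-2}+2\phi v^{-3})=3G-\cC$. Then \eqref{expand} becomes
\begin{equation}\label{inner}
\frac12\mathcal B_X(\phi,\phi)+A^{-2}\int\Big[F(3G-\cC)\frac{Xv}{v}-G\dv(FX)\Big]=-\int\cR\,X\phi .
\end{equation}
This extends to smooth fields that are tangent to the axis. Indeed, cutting off at $r\sim s$ costs at most $C\int_{\{r<2s\}}(s^{-1}|\nabla\phi|^2+G+|\cC|)$, which tends to zero by \eqref{morrey}.

Take $X=\lambda\,(z,0)$ and $X=\lambda x$ in \eqref{inner}. If we replace $a,F,Xv/v$ by $I,A^2,A\lambda$ and use $3A=2$, we get \eqref{T} and \eqref{D}.

It remains to estimate the errors. By \eqref{chart} and \eqref{flat}, the quantities
\[
a^{zz}-I,\quad a^{zy},\quad F-A^2,\quad\text{their derivatives along }X,\quad\text{and}\quad Xv/v-A\lambda
\]
are $O(\eta r)$. The quantities $a^{yy}-I$ and $Xa^{yy}$ are $O(\eta)$. The $y$-components of $\nabla X^k\phi_k$ are $O(|\phi_y|+r|\nabla\phi|)$. Hence all replacement errors, including those in \eqref{O}, are bounded by $C\eta\int(r\cQ+|\phi_y|^2)\le C\eta\delta^2$.

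Finally, \eqref{nc} and the Cauchy--Schwarz inequality give
\begin{equation}\label{cs}
\int_{B'\cap\{r<s\}}\big(r^{-1/3}|\nabla\phi|+r^{-4/3}|\phi|\big)\le Cs^{1/6}\delta .
\end{equation}
So the terms containing $\cR$ are $O(\rho\delta)$.
\end{proof}

\begin{lem}\label{test}
Let $\psi\in\cP_d$. Let $h\in C_c^\infty(0,R)$, where $R$ is the radius of $B$, and assume that $\int h(s)s^{N-1+2d}ds=0$. Then
\[
\Big|\int\phi\,\psi\,h(|x|)\Big|\le C\big(\delta^{8/7}+\eta\delta+\rho\big).
\]
\end{lem}

\begin{proof}
We can write $h=\zeta''+\frac{N-1+2d}{s}\zeta'$, where $\zeta$ is constant near $0$ and vanishes near $R$. Then $h\psi=L(\zeta\psi)$. By (J1), $\zeta\psi=XV$ for some $X\in C^1_c(B)$.

Let $\Lambda^0_X$ be the functional $\Lambda_X$ with $(a,F,\tilde P,v)$ replaced by $(I,A^2,0,V)$. Integration by parts gives $\Lambda_X^0(\phi)=\int\phi\,L(XV)$ when $\phi$ vanishes near the axis. By \eqref{cs} the same holds for our $\phi$, and also $|\Lambda_X(\phi)-\Lambda_X^0(\phi)|\le C\eta\delta$.

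By \eqref{expand}, $|\Lambda_X(\phi)|\le C\rho+C\int(|\nabla\phi|^2+G)$, with the integral taken over the support of $X$. In $\{r<s\}$ we use $G\le C(u^{-1}+v^{-1}+|\phi|v^{-2})$ together with \eqref{morrey} and \eqref{cs}. In $\{r>s\}$ we use \eqref{nc}. This gives
\[
\int(|\nabla\phi|^2+G)\le C(s^{4/3}+s^{1/6}\delta+s^{-1}\delta^2).
\]
Now take $s=\delta^{6/7}$.
\end{proof}

\subsection{The sign of the cubic term}

Consider a sequence $(u_j,v_j)$ and numbers $\delta_j\to0$. Assume that on each $B_R$ with $R<R_0\le\infty$, conditions \eqref{flat} hold with $\eta_j\to0$ and $\rho_j=o(\delta_j)$, and that
\[
\int_{B_R}(\phi_j^2+|\nabla_y\phi_j|^2)\le C_R\delta_j^2 .
\]
By \eqref{nc} and interior estimates, a subsequence of $\phi_j/\delta_j$ converges to some $\phi$, in $C^1_{loc}$ off the axis and in $L^2_{loc}(B_{R_0})$. Moreover, $r\nabla\phi_j/\delta_j$ converges in $L^2_{loc}$, and $L\phi=0$ off the axis. We may also assume that
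\[
\delta_j^{-2}\,\nabla_y\phi_j\otimes\nabla_y\phi_j\,dx\rightharpoonup\phi_y\otimes\phi_y\,dx+\mu,
\]
where $\mu$ is a nonnegative matrix-valued measure on the axis.

\begin{prop}\label{sign}
In this situation the following hold.
\begin{enumerate}
\item There is a nonnegative measure $\nu$ on the axis such that $\delta_j^{-2}\int\lambda\,\cC_j\to\nu(\lambda)$ for every axisymmetric test function $\lambda$. Moreover, $\tr\mu\le A\nu$.
\item If $\nu=0$ and $\phi$ is homogeneous of degree $d$, then $\phi\in\cP_d$.
\end{enumerate}
\end{prop}

\begin{proof}
Define
\[
\cF_\lambda(\phi)=\int\lambda|\phi_y|^2-(\nabla\lambda\cdot\nabla\phi)\,r\phi_r+\frac12r\lambda_r\big(|\nabla\phi|^2-\omega^2r^{-2}\phi^2\big).
\]
Since $r\lambda_r=O(r^2)$, estimate \eqref{nc} lets us pass to the limit in \eqref{T}. So the limit $\nu(\lambda)$ exists, and
\begin{equation}\label{nuF}
A\nu(\lambda)=\tr\mu(\lambda)+\cF_\lambda(\phi).
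\end{equation}
Multiplying $L\phi=0$ by $\lambda r\phi_r$ shows that $\cF_\lambda$ vanishes on all solutions when $\lambda$ is supported off the axis.

Let $\chi_\eps=\chi(r/\eps)$, where $\chi$ is nonincreasing, equal to $1$ near $0$ and compactly supported. Then $\cF_\lambda=\cF_{\lambda\chi_\eps}$ on solutions. If $\phi$, $\phi_y$ and $r\nabla\phi$ are square integrable, we may let $\eps\to0$ and obtain
\begin{equation}\label{flux}
\cF_\lambda(\phi)=\lim_{\eps\to0}\frac12\int\lambda\,r|\chi_\eps'|\Big(\phi_r^2+\frac{\omega^2\phi^2-\phi_\theta^2}{r^2}\Big).
\end{equation}
This limit is zero for every regular Jacobi field. For $k\ge2$ the reason is that $\gamma_k>0$. For $k=1$ the leading terms cancel because $\gamma_1^2+\omega^2=1$, and the remainder is $O(\eps^{4/3})$.

Write $\phi=\phi_0+\phi^\perp$, where $\phi_0$ is the mean in $\theta$. By Lemma \ref{test}, for each $\psi\in\cP_d$ the function $s\mapsto\int_{S^{N-1}}\phi(s\,\cdot)\psi$ is a multiple of $s^d$. By (J2), $\phi^\perp$ is therefore an $L^2_{loc}$-convergent sum of homogeneous regular Jacobi fields. By (J3) the sum also converges in the norms that control $\cF_\lambda$. Hence $\cF_\lambda(\phi^\perp)=0$, and $\cF_\lambda(\phi)=\cF_\lambda(\phi_0)$ by orthogonality in $\theta$.

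By \eqref{flux}, $\cF_\lambda(\phi_0)\ge0$ whenever $\lambda\ge0$. Together with \eqref{nuF}, this proves (1).

In case (2), homogeneity gives $\phi^\perp\in\cP_d$, and \eqref{nuF} gives $\cF_\lambda(\phi_0)=0$. Expand
\[
\phi_0=|y|^d\sum_lg_l(r/|y|)\,Y_l(y/|y|)
\]
in spherical harmonics of $\R^m$, that is, into even and odd parts if $m=1$. Each $g_l(t)$ solves a linear ODE with a regular singular point at $t=0$ and exponents $\pm i\omega$. So $t^2g_l'^2+\omega^2g_l^2$ has a positive limit as $t\to0$, unless $g_l\equiv0$. Take $\lambda\ge0$ in \eqref{flux} to be radial in $y$ and supported away from $y=0$. We conclude that every $g_l$ vanishes.
\end{proof}

\section{Refined Singular Behavior}

This section proves Theorem \ref{thm1}(2). We first obtain a power rate of convergence to a cylinder, and then improve it to all orders.

\subsection{Uniqueness of the tangent function}

For normalized $u$ set
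\[
\delta_*=\min_T\|u-d_T^A\|_{L^2(B_1)},\qquad J=\int_{B_1\setminus B_{1/8}}|x|^{-N-2A}(x\cdot\nabla u-Au)^2,
\]
where $T$ runs over the $(N-2)$-dimensional subspaces. The next lemma is a one-sided substitute for the \L ojasiewicz--Simon inequality.

\begin{lem}\label{loj}
There is $\delta_0>0$ with the following property. If $\Theta(0)\ge\Theta_0$, $\delta_*\le\delta_0$, and the data have size $\eta\le\delta_0$, then
\[
W(\tfrac12)-\Theta_0\le C(\delta_*^2+\eta),\qquad \delta_*^2\le C(J+\eta).
\]
\end{lem}

\begin{proof}
Rotate so that the optimal plane is the axis, and use the model $b=0$, $w=0$. Then \eqref{flat} holds with $\eta$ and $\rho$ replaced by $C\eta$. The errors in Lemma \ref{ident} are $O(\eta)$. Passing to the chart changes $u$ by $O(\eta)$ in $L^2$, and it changes smoothly weighted energies by $O(\eta)$.

Let $\zeta\in C_c^\infty(B_{3/4})$ be radial, nonincreasing and constant near $0$. Expand $W$ at $V$. The terms linear in $\phi$ cancel because $V$ is homogeneous, and we get
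\[
\int|\zeta'(s)|s^{N-A}(W(s)-\Theta_0)\,ds=\frac12\int\zeta\,\cE+\frac A2\int\phi^2\frac{\zeta'}{|x|}+O(\eta).
\]
By \eqref{O} this becomes
\begin{equation}\label{monneau}
\int\zeta\,\cC+2\int|\zeta'|s^{N-A}(W-\Theta_0)\,ds=\frac12\int\phi^2\Big(\Delta\zeta+\frac{2A\zeta'}{|x|}\Big)+O(\eta).
\end{equation}
Choose $\zeta$ to be the square of a cutoff function, equal to $1$ on $B_{1/2}$. By \eqref{T} and the first estimate in \eqref{nc},
\[
A\int\zeta\,\cC\ge\frac12\int\zeta|\phi_y|^2-C(\delta_*^2+\eta).
\]
By \eqref{mono}, $W\ge\Theta_0-C\eta$, and $W(s)\ge W(\frac12)-C\eta$ for $s\ge\frac12$. Hence
\begin{equation}\label{simon}
\int_{B_{1/2}}|\phi_y|^2+W(\tfrac12)-\Theta_0\le C(\delta_*^2+\eta).
\end{equation}
This gives the first inequality.

Suppose that the second inequality fails. Then there is a sequence with $\delta_j:=\delta_{*,j}\to0$ and $J_j+\eta_j=o(\delta_j^2)$. By \eqref{simon}, Proposition \ref{sign} applies in $B_{1/2}$. The limit satisfies $x\cdot\nabla\phi=A\phi$ in $B_{1/2}\setminus B_{1/8}$. Since $\phi$ is analytic off the axis, it is homogeneous of degree $A$ in all of $B_{1/2}$.

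Now divide \eqref{monneau} by $\delta_j^2$, with $\zeta$ supported in $B_{1/2}$. By homogeneity the right side tends to zero, so $\nu(\zeta)\le0$. Proposition \ref{sign} gives $\nu=0$ and $\phi\in\cP_A$.

Because $J_j=o(\delta_j^2)$, the convergence $(u_j-V)/\delta_j\to\phi$ extends to $L^2(B_1)$. By (J1), a small rotation of the axis reduces the distance from $u_j$ to the cylinder to $o(\delta_j)$. This contradicts the definition of $\delta_j$.
\end{proof}

\begin{prop}\label{unique}
Let $x_0\in Z_c$. There are a ball $B$ centered at $x_0$ and a number $\sigma_0>0$ such that $S=Z_c\cap\bar B$ is compact and
\[
\sup_{B_s(x)}\big|u-c(x)\,d_{x+T_x}^A\big|\le Cs^{A+\sigma_0}\quad\text{for }x\in S\text{ and small }s .
\]
The planes $T_x$ depend continuously on $x\in S$.
\end{prop}

\begin{proof}
Let $S=\{x\in Z\cap\bar B:\Theta(x)\ge\Theta_0\}$. This set is compact and contains $Z_c\cap\bar B$.

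Normalize at $x\in S$. Let $\delta_*(s)$ and $J(s)$ be the above quantities for the rescaling by $s$, and put $D(s)=W(s)-\Theta_0+C_1s$. For large $C_1$, \eqref{mono} shows that $D$ is nonnegative and nondecreasing, and that $D(s)-D(s/8)\ge J(s)+s$. As long as $s$ is small and $\delta_*(s)\le\delta_0$, Lemma \ref{loj} gives
\[
\delta_*(s)^2+D(s/8)\le C\big(D(s)-D(s/8)\big).
\]
Hence $D(s/8)\le\vartheta D(s)$ for a fixed $\vartheta<1$, and $\delta_*(s/8)\le C\delta_*(s)\le CD(s)^{1/2}$.

Since $x_0\in Z_c$, we can choose $s_0$ so that $\delta_*(s_0)$ and $D(s_0)$ are as small as we like at $x_0$. By continuity they are small at all $x\in S$ if $B$ is small. We may then iterate, and $\delta_*(s)$ decays like a power of $s$, uniformly on $S$.

The optimal planes at scales $s$ and $s/8$ differ by $O(\delta_*(s))$. So they converge at a uniform power rate to a plane $T_x$, which is therefore continuous in $x$. Interpolation with the H\"older bound gives the stated estimate. In particular $S\subset Z_c$.
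\end{proof}

\subsection{Expansion to all orders}

At each $x\in S$ we normalize $u$ and rotate $T_x$ onto the axis. Fix $K>1$. A \emph{family} is a collection of models $(b_x,w_x)$, $x\in S$, that is bounded in a fixed finite-dimensional space and has accuracy $K$ with a uniform constant. Families exist by Lemma \ref{formal}.

Let $\phi_{x,s}$ be the difference $u-v_x$, written in the chart and rescaled by $s$. Define
\[
E(s)^2=\sup_{x\in S}\int_{B_1}\big(\phi_{x,s}^2+|\nabla_y\phi_{x,s}|^2\big),\qquad \kappa=\liminf_{s\to0}\frac{\log E(s)}{\log s}.
\]
We call $\kappa$ the \emph{order} of the family. It is always positive. Indeed, Proposition \ref{unique} bounds $\sup_{B_2}|\phi_{x,s}|$ by a power of $s$. Testing \eqref{diff} with a cutoff multiple of $\phi_{x,s}$ and using \eqref{morrey}, we get $\int_{B_1}|\nabla\phi_{x,s}|^2\le C\sup_{B_2}|\phi_{x,s}|$.

\begin{lem}\label{peak}
Suppose a family has order $\kappa<K$, and let $d=A+\kappa$. Then there are $x_j\in S$, $s_j\to0$ and $\delta_j=s_j^{\kappa+o(1)}$ such that $\phi_{x_j,s_j}/\delta_j$ converges in $L^2_{loc}(\R^N)$ to a nonzero element of $\cP_d$. In particular $\kappa\ge1$.
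\end{lem}

\begin{proof}
\textbf{Step 1.} We choose the scales as P\'olya peaks. The function $p(t)=\log E(e^{-t})+\kappa t$ satisfies $\limsup_{t\to\infty}p(t)/t=0$. Take $\tau_j\to\infty$ with $p(\tau_j)=o(\tau_j)$. For fixed $\eps>0$, let $t_j$ maximize $p(t)-\eps|t-\tau_j|$ up to an error of $1$. Then
\[
t_j/\tau_j\to1,\qquad p(t_j)=o(t_j),\qquad p(t)\le p(t_j)+1+\eps|t-t_j|.
\]
Let $\eps\to0$ along a diagonal sequence, and set $s_j=e^{-t_j}$ and $\delta_j=E(s_j)$. Then $\delta_j=s_j^{\kappa+o(1)}$, and
\[
\limsup_{j\to\infty}E(Rs_j)/\delta_j\le CR^\kappa\quad\text{for all }R>0 .
\]
Choose $x_j$ at which the integral defining $E(s_j)^2$ is at least $\delta_j^2/2$.

Since $\rho_j=O(s_j^{K+1})=o(\delta_j)$, Proposition \ref{sign} applies on $\R^N$. By interior estimates and \eqref{nuF}, the limit satisfies
\begin{equation}\label{growth}
\int_{B_R}\big(\phi^2+r^2|\nabla\phi|^2+R^2|\phi_y|^2\big)+R^2(\tr\mu+\nu)(B_R)\le CR^{N+2d}
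\end{equation}
for all $R>0$.

\textbf{Step 2.} Let $\lambda$ be radial, and put $\lambda_1=m\lambda+x\cdot\nabla\lambda$. Insert \eqref{O} into \eqref{D} and pass to the limit. This gives
\[
A\nu(\lambda)+\frac12\nu(\lambda_1)=\frac14\int\phi^2\Delta\lambda_1-\int\frac{\lambda'}{|x|}\Big[(x\cdot\nabla\phi)^2dx+y\cdot d\mu\,y\Big].
\]
We now use the Emden--Fowler variables $t=\log|x|$ and $\Psi=|x|^{-d}\phi$. Let $H(t)=\int_{S^{N-1}}\Psi^2$ and $\ell=N-2+2d$. Let $n$ and $n'$ be the images on the $t$-line of the nonnegative measures $|x|^{-\ell}\nu$ and $|x|^{-\ell-2}\,y\cdot\mu\,y$.

Take $\lambda=e^{-\ell t}\chi(t)$, and put $g=\ell\chi-\chi'$. Then
\[
\lambda_1=e^{-\ell t}(\chi'-2d\chi),\qquad \Delta\lambda_1=-e^{-(\ell+2)t}(\partial_t-2d)^2g .
\]
Since $\int_{S^{N-1}}(\Psi_t+d\Psi)^2=\|\Psi_t\|^2+dH'+d^2H$, an integration by parts yields
\begin{equation}\label{weiss}
\int\Big(\kappa\chi-\frac12\chi'\Big)dn+\int g\,dn'+\int g\,\|\Psi_t\|^2_{L^2(S^{N-1})}dt=\frac14\int Hg''\,dt .
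\end{equation}
By \eqref{growth}, the measures $n$, $n'$, $H\,dt$ and $\|\Psi_t\|^2dt$ are uniformly bounded on unit intervals. So we may take $\chi=\exp(-\eps\sqrt{1+t^2})$. For small $\eps$ we have $\kappa\chi-\frac12\chi'\ge\frac\kappa2\chi$ and $g\ge\frac\ell2\chi$, while the right side of \eqref{weiss} is $O(\eps)$.

Letting $\eps\to0$, we obtain $n=0$ and $\Psi_t=0$. Also $\nu(\{0\})=0$ by \eqref{growth}. Thus $\nu=0$, and $\phi$ is homogeneous of degree $d$. Proposition \ref{sign} gives $\mu=0$ and $\phi\in\cP_d$.

Since $\mu=0$, our choice of $x_j$ implies $\int_{B_1}(\phi^2+|\phi_y|^2)\ge\frac12$. So $\phi\neq0$, and (J1) gives $\kappa\ge1$.
\end{proof}

\begin{prop}\label{allorders}
For every $K>1$ there is a family of order at least $K$.
\end{prop}

\begin{proof}
By Lemma \ref{peak}, the orders below $K$ belong to a finite set. So it suffices to start from a family of order $\kappa\in[1,K)$ and construct a family of larger order. Let $d=A+\kappa$. Below, $\eps>0$ is arbitrarily small, and all estimates are uniform in $x\in S$.

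\textbf{Step 1: the leading coefficient.} Fix $0\le\chi\in C_c^\infty(\frac12,1)$ with $\chi\not\equiv0$, and regard it as a radial function. For $\psi\in\cP_d$ put $I(s)=s^{-\kappa}\int\phi_{x,s}\psi\chi$. For $\vartheta\in[\frac12,1]$ we have
\[
I(s)-I(\vartheta s)=s^{-\kappa}\int\phi_{x,s}\,\psi\,h,\qquad h=\chi-\vartheta^{-N-2d}\chi(\cdot/\vartheta).
\]
Lemma \ref{test} applies to $h$, with $\delta=Cs^{\kappa-\eps}$, $\eta=Cs$ and $\rho=Cs^{K+1}$. Since $\kappa\ge1$, it gives $|I(s)-I(\vartheta s)|\le Cs^{1/8}$. Hence there is a bounded collection $\psi_x\in\cP_d$ such that
\begin{equation}\label{proj}
\int(\phi_{x,s}-s^\kappa\psi_x)\,\psi\chi=O(s^{\kappa+1/8})\quad\text{for each }\psi\in\cP_d .
\end{equation}

\textbf{Step 2: the new family.} By (J1), write $\psi_x=-\hat b_x\cdot\nabla_zV+V\hat w_x$. Let $v'_x$ be the model $(b_x+\hat b_x,\,w_x+\hat w_x)$, and let $\Phi'$ be its chart.

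At scale $s$, the old graph and $f-A^2$ are $O(s)$, and the graph changes by $s^\kappa\hat b_x$. The chart depends smoothly on the graph and on $f$. Linearizing at the flat data, we find in each $C^k(B_2)$ that
\[
\Phi'^{-1}\circ\Phi=\mathrm{id}+s^\kappa\big(-\hat b_x(y),\ \nabla_y(z\cdot\hat b_x(y))\big)+O(s^{\kappa+1}).
\]
At the same scale $w_x=O(sr)$. Hence, in the old chart, Taylor's formula gives
\[
v_x'-v_x-s^\kappa\psi_x=O(s^{\kappa+1}r^{-4/3})\quad\text{for }r\ge s^{1/8},
\]
and this difference is $O(s^{\kappa+1})$ in $C^2$ for $r\ge\frac12$.

Since $L\psi_x=0$, the rescaled residual of $v'_x$ is $O(s^{\kappa+1})$ for $r\ge\frac12$. A nonzero element of $\cA$ cannot vanish on an open cone. So the expansion in Lemma \ref{formal} has no terms of degree less than $\kappa+1$, and that lemma restores accuracy $K$ by adding terms of degree at least $\kappa+1$. We obtain a family, still denoted by $v_x'$, such that at scale $s$
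\begin{equation}\label{compare}
v_x'-v_x-s^\kappa\psi_x=O(s^{\kappa+1/2})\quad\text{in }B_1\cap\{r\ge s^{1/8}\}.
\end{equation}

\textbf{Step 3: the order increases.} Suppose that the new family has order $\kappa'\le\kappa$. Lemma \ref{peak} gives $x_j$, $s_j$ and $\delta_j=s_j^{\kappa'+o(1)}$ such that $\phi_j'/\delta_j\to\psi'\ne0$ in $\cP_{A+\kappa'}$. The transition maps tend to the identity in $C^1$, so this $L^2$ convergence also holds in the old charts.

Put $\xi_j=\phi_{x_j,s_j}-s_j^\kappa\psi_{x_j}$. Then $\|\xi_j\|_{L^2(B_1)}\le Cs_j^{\kappa-\eps}$. By \eqref{compare}, $\xi_j=\phi'_j+o(\delta_j)$ on $\{r\ge s_j^{1/8}\}$.

If $\kappa'<\kappa$, then $\xi_j=o(\delta_j)$ in $L^2$. So $\psi'=0$, which is a contradiction.

If $\kappa'=\kappa$, use \eqref{proj} with $\psi=\psi'$. Since $\psi'=O(r^{-1/3})$, the region $\{r<s_j^{1/8}\}$ contributes at most $Cs_j^{\kappa-\eps+1/12}=o(\delta_j)$. Dividing \eqref{proj} by $\delta_j$, we get $\int\psi'^2\chi=0$, again a contradiction.
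\end{proof}

\subsection{Proof of Theorem \ref{thm1}(2)}

We return to the original variables. Proposition \ref{allorders} and interpolation with the H\"older bound give the following. For every integer $K\ge2$ and every $x\in S$ there are a smooth $(N-2)$-dimensional submanifold $M_x^K$, tangent to $T_x$ at $x$, and a function $v_x^K$ such that
\begin{equation}\label{final}
|u-v_x^K|\le C_Ks^K,\qquad \big|v_x^K-c\,d_{M_x^K}^{2/3}\big|\le C_K\,d_{M_x^K}^{5/3}\qquad\text{in }B_s(x),\quad s\le s_K .
\end{equation}
The second estimate follows from $w=O(r)$ and the definition of $\Phi$.

Shrink $B$ so that all $T_x$ are close to $T_{x_0}$, and let $\pi$ be the projection onto $T_{x_0}$. Near $x$, the manifold $M_x^K$ is the graph of a function $g_x^K$ over $T_{x_0}$. The derivatives of $g_x^K$ of each order are bounded uniformly in $x$.

Let $x,x'\in S$ with $|x-x'|\le s$ and $s$ small. The function $v^K_{x'}$ vanishes on $M_{x'}^K$. So by \eqref{final}, each point of $M^K_{x'}\cap B_{4s}(x)$ lies within $C_Ks^K$ of $M_x^K$. Hence $|g_x^K-g_{x'}^K|\le C_Ks^K$ on $B_s(\pi x)$. Taylor's formula and the equivalence of norms on polynomials then give
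\[
|\partial^\beta(g_x^K-g_{x'}^K)(\pi x)|\le C_Ks^{K-|\beta|},\qquad|\beta|<K .
\]
The case $K=2$ shows that $|x-x'|\le2|\pi x-\pi x'|$ if $B$ is small. The same comparison, with $x=x'$ and two values of $K$, shows that $\partial^\beta g_x^K(\pi x)$ does not depend on $K>|\beta|$.

These numbers therefore form a $C^\infty$ Whitney jet on the compact set $\pi(S)$. By Whitney's extension theorem \cite{Wi}, they are the derivatives of a single function $g\in C^\infty$. Let $M$ be the graph of $g$. Then $S\subset M$, and $M$ lies within $C_Ks^K$ of $M_x^K$ in $B_s(x)$.

Given a point of $B$, apply \eqref{final} at the nearest point of $S$. Since $K$ is arbitrary, we obtain \eqref{main}. \qed

\section{Solutions with a Prescribed Rupture Set}

This section proves Theorem \ref{thm2}. Let $U(r)$ be the radial solution of $\Delta U=A^2U^{-2}$ in $\R^2$ with $U(0)=1$. In the variable $t=\log r$, the function $g=r^{-A}U$ solves
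\[
g''+2Ag'+A^2(g-g^{-2})=0 .
\]
This equation is damped, so $g\to1$. The characteristic roots at $g=1$ are $-A\pm i\omega$. Therefore $(r\partial_r)^k(U-r^A)$ is bounded on $\{r\ge1\}$ for each $k$.

Let $\ell(y)$ be a regularized distance to $S$ \cite[Chapter VI]{St}. Thus $\ell\approx d_S$ and $|\partial^\beta\ell|\le C\ell^{1-|\beta|}$ off $S$. Set
\[
\eps=e^{-1/\ell},\qquad \varrho=(r^2+\eps^2)^{1/2},\qquad u_0=\eps^AU(r/\eps)\approx\varrho^A .
\]
We work where $\ell$ and $r$ are small. Let $\cS^\gamma$ be the class of functions $h$ that are radial in $z$, smooth for $y\notin S$, and satisfy
\[
|\partial_z^\alpha\partial_y^\beta h|\le C\eps^A\varrho^{\gamma-|\alpha|}\ell^{-C}
\]
for all $\alpha,\beta$, with $C$ depending on $h,\alpha,\beta$. Then $\nabla_yu_0\in\cS^0$.

\textbf{Step 1: a formal solution.} Let $\gamma>0$ and $h\in\cS^{\gamma-2}$. We claim that the radial solution of
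\[
(\Delta_z+2A^2u_0^{-3})\xi=h,\qquad \xi|_{r=0}=0,
\]
belongs to $\cS^\gamma$. In the variable $z/\eps$ the operator is $\Delta+2A^2U^{-3}$, which does not depend on $y$. Its radial null solutions are bounded at infinity, with Wronskian proportional to $1/r$. So the claim follows from variation of constants and interior estimates.

Define $u_1,u_2,\dots$ in this way by
\[
(\Delta_z+2A^2u_0^{-3})u_j=-\Delta_yu_{j-1}+A^2u_0^{-2}\,p_j\Big(\frac{u_1}{u_0},\dots,\frac{u_{j-1}}{u_0}\Big).
\]
Here $p_j(a_1,\dots,a_{j-1})$ is the nonlinear part of the coefficient of $t^j$ in $(1+\sum_it^ia_i)^{-2}$. Since $\eps\le\varrho$ and $3A=2$, induction shows that the right side lies in $\cS^{2j-2}$. Hence $u_j\in\cS^{2j}$.

\textbf{Step 2: summation.} Let $\chi$ be a cutoff function that equals $1$ near $0$ and vanishes on $[1,\infty)$. Put
\[
u=u_0+\sum_{j\ge1}\chi\Big(\frac{\varrho}{c_j\ell^{\,n_j}}\Big)u_j .
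\]
Choose first $n_j$ large and then $c_j$ small, so that all derivatives $\partial_z^\alpha\partial_y^\beta$ of the $j$-th term with $|\alpha|+|\beta|\le j$ are bounded by $2^{-j}\eps^A\varrho^{j-|\alpha|}$. Then $|u-u_0|\le\eps^A\varrho$, and so $u\approx\varrho^A$.

The part of $u_j$ removed by the cutoff is supported where $\varrho\ge c\,\ell^{n_j}$, so it lies in every $\cS^\gamma$. Consequently $u-\sum_{j\le J}u_j\in\cS^{J+1}$ for each $J$. Expanding $u^{-2}$ about $u_0$ to order $J$ and using Step 1, we find
\[
\Delta u-A^2u^{-2}\in\cS^{J-1}\quad\text{for every }J .
\]

\textbf{Step 3: conclusion.} Define $f=u^2\Delta u$ for $y\notin S$. Every derivative of $f-A^2$ is $O(\eps^A\ell^{-C})$, and so tends to zero as $\ell\to0$. Hence $f$ extends smoothly by the value $A^2$ on $\R^2\times S$. It is positive in a neighborhood $\Omega$ of $\{0\}\times S$.

Set $u=V$ on $\R^2\times S$. Then $u$ solves \eqref{eq} classically off the axis, and it vanishes exactly on $\{0\}\times S$. It satisfies $u\ge cV$ and $|\nabla u|\le Cr^{-1/3}$, so $u\in C^{2/3}_{loc}\cap H^1_{loc}$ and $u^{-2}\in L^1_{loc}$. The boundary terms on $\{r=s\}$ in the weak equation and in \eqref{stat} are $O(s^{1/3})$. Thus $u$ is a stationary solution.

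Finally, $|u-V|\le C\eps^A$, so every rupture point is cylindrical. \qed

\appendix
\section{Proof of Lemma \ref{compact}}

Let $\zeta$ be a cutoff function for $B_s(x)$. Test \eqref{eq} with $\zeta$ and with $(u_j-u_j(x))\zeta^2$. Since the oscillation of $u_j$ on $B_{2s}(x)$ is $O(s^A)$, this gives the bounds on $u_j^{-2}$ and $|\nabla u_j|^2$ in \eqref{morrey}. The bound on $u_j^{-1}$ follows from the Cauchy--Schwarz inequality. In particular, $\sup_{B_s(x)}u_j\ge cs^A$.

Let $\mu_j=u_j^{-2}dx$, and fix small constants $c_1$ and then $\vartheta$. Suppose that $u_j(x)\le\vartheta t$, and put $s=c_1t^{3/2}$. By the H\"older bound and the lower bound above, $B_s(x)$ contains a ball of comparable radius on which $\vartheta t<u_j\le t$. This ball has $\mu_j$-measure at least $c\,\mu_j(B_{5s}(x))$.

Vitali's covering lemma now gives, for $B'\Subset B''\Subset B_2$ and small $t$,
\[
\mu_j(B'\cap\{u_j\le\vartheta t\})\le C\mu_j(B''\cap\{\vartheta t<u_j\le t\}).
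\]
Summing over $t=\vartheta^i$, we get $\mu_j(B'\cap\{u_j\le\vartheta^k\})\le C/k$ for large $k$. So the functions $u_j^{-2}$ are locally equi-integrable.

Along a uniformly convergent subsequence, $u_j^{-2}$ and $u_j^{-1}$ therefore converge in $L^1_{loc}$. Testing the difference of two equations with $(u_j-u_k)\zeta^2$ gives convergence in $H^1_{loc}$. Hence \eqref{eq} and \eqref{stat} pass to the limit. \qed

\section{Proof of Lemma \ref{liouville}}

Suppose first that $U(z_0)=0$. The function $W$ centered at $z_0$ is nondecreasing. It has the same limit at $0$ and at $\infty$, because both the tangent function and the blow-down equal $V$. By \eqref{mono}, $U=V(\cdot-z_0)$. Since $\frac38>\frac13$, the decay hypothesis forces $z_0=0$.

Suppose now that $U>0$. We use moving planes, as in \cite{GW2}. For $\lambda>0$ let
\[
w_\lambda(z)=U(z)-U(2\lambda-z_1,z_2)\quad\text{in }\{z_1>\lambda\},
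\]
and let $g=r^{1/10}\cos(0.97\,\theta)$. The function $w_\lambda$ is bounded below, and $g\to\infty$ in this half-plane. So a negative infimum of $w_\lambda/g$ is attained.

At such a minimum point, $\Delta w_\lambda+qw_\lambda=0$ with $q\le2A^2U^{-3}$. There is $R$ such that $2A^2U^{-3}<0.9\,r^{-2}$ for $r\ge R$, while $\Delta g<-0.93\,r^{-2}g$. Hence the minimum point lies in $B_R$. In particular, $w_\lambda\ge0$ for $\lambda\ge R$.

Let $\lambda_0$ be the least number such that $w_\lambda\ge0$ for all $\lambda>\lambda_0$, and suppose that $\lambda_0>0$. For large $t$,
\[
w_{\lambda_0}(t,0)\ge ct^{-1/3}-Ct^{-3/8}>0 .
\]
So $w_{\lambda_0}>0$ in the half-plane, and $\partial_1w_{\lambda_0}>0$ on its boundary by Hopf's lemma. On the other hand, along some sequence $\lambda\uparrow\lambda_0$ the negative minimum points converge to a point where $w_{\lambda_0}$ and $\nabla w_{\lambda_0}$ both vanish. This is impossible, so $\lambda_0=0$. The direction was arbitrary, and hence $U$ is radial.

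In the variable $t=\log r$, the difference $\phi=U-V$ satisfies $\phi''+(\omega^2+O(e^{-t}))\phi=0$. No nonzero solution of this equation tends to zero. So $U=V$, which contradicts $U>0$. \qed

\end{document}
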